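# Total loss of Sobolev regularity for the 3D Euler equations, and the sharp loss for Navier–Stokes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct initial data in $\bigcap_{s<5/2}H^s(\mathbb R^3)$ whose unique admissible Euler solution belongs to no $H^\sigma$, $\sigma>0$, at any positive time of a prescribed interval. For the Navier–Stokes equations with data in $H^s$, $0<s<1/2$, we show that the data control the time averages of the $\dot H^\sigma$ norm exactly when $\sigma\le 4s/(5-2s)$. Both results come from following a centrifugal instability of frequency $k$ until its velocity amplitude is a negative power of $\log k$.

## 1. Introduction

We study
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0\qquad\text{on }\mathbb R^3. \tag{1.1}$$
These are the Euler equations if $\nu=0$ and the Navier–Stokes equations if $\nu=1$. All initial data are divergence free.

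A solution is *regular* on $[0,T_0]$ if it lies in $C([0,T_0];H^j)$ for every $j$. A weak solution $u\in C_w([0,T_0];L^2)$ is *admissible* if
$$\|u(t)\|_2^2+2\nu\int_0^t\|\nabla u\|_2^2\le\|u(0)\|_2^2\qquad\text{for all }t,$$
where the integral is omitted if $\nu=0$. Leray–Hopf solutions are admissible.

### Previous results

The Euler equations are locally well posed in $H^s$ for $s>5/2$ [KP] and ill posed for $s=5/2$ [BL]. Luo [L1] proved norm inflation from $H^s$ to the same $\dot H^s$, at one time, for Euler when $0<s<5/2$ and for Navier–Stokes when $0<s<1/2$. He noted that his argument does not give nonexistence in $L^\infty_tH^s$.

For 3D Euler, the strongest loss of regularity that we know of is due to Jeong, Martínez-Zoroa and Ożański [JMO]. In terms of velocity, for $1<s<5/2$ they construct a solution with Sobolev exponent exactly $s/(1+ct)$ on a short time interval. In two dimensions, Córdoba, Martínez-Zoroa and Ożański [CMO] obtained an instantaneous loss across a fixed gap, down to an exponent above $1$. Loss of all regularity is known for linear transport equations [ACM].

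For Navier–Stokes, inflation within a single supercritical space has been extended to Besov spaces by Luo [L2], and to $L^p$, $2<p<3$, by Chen and Xie [CX].

The recent Euler blow-up theorems [O, ABC, SWZ] give unbounded vorticity from smooth data. That conclusion does not imply growth in $H^\sigma$ for $\sigma<5/2$, and we do not use these theorems.

### New results

**Theorem 1 (Euler: inflation of every positive Sobolev norm).** Let $0<s<5/2$, $\sigma>0$ and $0<\varepsilon<1$. There is an axisymmetric $u_0\in C_c^\infty$ with $\|u_0\|_{H^s}\le\varepsilon$ whose Euler solution is regular on $[0,1/\varepsilon]$ and satisfies
$$\|u(t)\|_{\dot H^\sigma}\ge1/\varepsilon\qquad\text{for all }t\in[\varepsilon,1/\varepsilon].$$

The case $\sigma=s$, $t=\varepsilon$ gives Luo's theorem.

**Theorem 2 (Euler: instantaneous total loss).** Let $0<s<5/2$ and $\varepsilon,T_0>0$. There is $u_0\in C^\infty\cap\bigcap_{s'<5/2}H^{s'}$ with $\|u_0\|_{H^s}\le\varepsilon$ that has exactly one admissible Euler solution on $[0,T_0]$. This solution conserves energy, lies in $C([0,T_0];L^2\cap C^\infty_{\rm loc})$, and satisfies
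$$u(t)\notin H^\sigma(\mathbb R^3)\qquad\text{for every }t\in(0,T_0]\text{ and every }\sigma>0.$$

By local well-posedness and energy conservation, $5/2$ cannot be raised and $\sigma=0$ cannot be included. As in [CMO, JMO], the solution is assembled from pieces placed farther and farther apart, so it is the global norm that is infinite.

**Theorem 3 (Navier–Stokes: the sharp loss).** Let $\nu=1$, $0<s<1/2$, and
$$\sigma_*=\frac{4s}{5-2s}<s.$$

(a) For every $\sigma>\sigma_*$ and $\varepsilon>0$ there are $u_0\in C_c^\infty$ with $\|u_0\|_{H^s}\le\varepsilon$ and $t\in(0,\varepsilon]$ such that the solution is regular on $[0,t]$ and $\frac1t\int_0^t\|u\|_{\dot H^\sigma}\ge1/\varepsilon$.

(b) Every admissible solution with $u_0\in H^s$ satisfies, for all $t>0$ in its interval of definition,
$$\frac1t\int_0^t\|u\|_{\dot H^{\sigma_*}}\le C_s\big(\|u_0\|_{H^s}+\|u_0\|_{H^s}^{1+\sigma_*/2}\big).$$

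Part (b) is a short application of Calderón's splitting [C]; see [BH] for related short-time estimates. We do not decide whether inflation at individual times can occur for $0<\sigma\le\sigma_*$.

**Theorem 4 (generic nonexistence).** Let $\nu=0$, $0<s<5/2$ and $\sigma_*=0$, or let $\nu,s,\sigma_*$ be as in Theorem 3. For $u_0$ in a dense $G_\delta$ subset of the divergence-free fields in $H^s$, every admissible solution satisfies
$$\limsup_{t\downarrow0}\frac1t\int_0^t\|u\|_{H^\sigma}=\infty\qquad\text{for all }\sigma>\sigma_*.$$
In particular, none belongs to $L^\infty(0,t;H^s)$ for any $t>0$.

### Method

A long vortex column that violates Rayleigh's criterion amplifies waves of axial frequency $k$ at a rate essentially independent of $k$ [B, LH]. We follow such a wave for a time $T\sim\log k$, from amplitude below $k^{-3}$ to amplitude $T^{-C}$. Its gradient is then almost $k$, so Lipschitz stability estimates do not apply. Three devices are used.

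1. Coordinates that move with the mean flow remove $k$ from the nonlinear estimates. A shrinking analytic norm then controls the secondary instabilities.
2. The column is chosen so that its true growth rate equals the bound given by the energy method.
3. An outer strain widens the column and slows the instability. Almost all of the growth exponent is therefore gained near the start of the time interval.

The need to adapt the phase for large oscillations appears in Cheverry [Ch]. The use of analyticity against shear instability goes back to [SSBF]. Centrifugal instability drives the blow-up in [EP]. Lagrangian coordinates with auxiliary phase variables are used in [SWZ], and an outer stagnation flow expands a vortex ring in [CX].

## 2. Standard facts and the main proposition

Let $\mathbb P$ be the Leray projection and $\Pi_N$ the Fourier cutoff to $|\xi|\le N$. Put $\mathcal H_c=\{f:e^{c|\xi|}\hat f\in L^2\}$. Up to decreasing $c$, these are the functions that extend holomorphically to a tube $|\operatorname{Im}x|<c$ with uniformly bounded $L^2$ norms on its slices.

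We use the following classical facts.

**(F1) Stability.** Let $j\ge3$, and let $v\in C^1([0,T_0];H^\infty)$ be divergence free. Put $f=\partial_tv+\mathbb P(v\cdot\nabla v)-\nu\Delta v$. If $u_0\in H^\infty$ and $\delta=\|u_0-v(0)\|_{H^j}+\|f\|_{L^1H^j}$ is small, then the solution with datum $u_0$ is regular on $[0,T_0]$ and $\|u-v\|_{L^\infty H^j}\le C\delta$. The threshold and $C$ depend only on $j$, $T_0$ and $\|v\|_{L^\infty W^{j+1,\infty}}$. This is the local theory [MB] together with the $H^j$ energy estimate for $u-v$.

**(F2) Weak–strong stability** (see [W]). If $u$ is admissible and $v$ is regular, then
$$\|(u-v)(t)\|_2^2+2\nu\int_0^t\|\nabla(u-v)\|_2^2\le\|(u-v)(0)\|_2^2\,\exp\Big(2\int_0^t\|\nabla v\|_\infty\Big).$$

**(F3) Persistence of analyticity** [BB, LO, KV]. A regular Euler solution on $[0,T_0]$ with datum in $\mathcal H_c$ lies in $C([0,T_0];\mathcal H_{c'})$ for some $c'>0$.

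We also use this consequence of (F1).

**(F4) Superposition.** Let $v^1,v^2$ be regular on $[0,T_0]$. For large $|x_0|$, the solution with datum $v^1(0)+v^2(0,\cdot-x_0)$ is regular on $[0,T_0]$. Its difference from $v^1+v^2(\cdot-x_0)$ tends to zero in every $L^\infty H^j$ as $|x_0|\to\infty$. Indeed, the cross terms tend to zero in $L^1H^j$.

An *outer flow* is an axisymmetric Euler solution $U\in C([0,1];\mathcal H_c)$, for some $c>0$, with
$$U(t,0)=0,\qquad \nabla U(t,0)=\alpha(t)\operatorname{diag}(\tfrac12,\tfrac12,-1).$$
The zero solution is an outer flow.

**Lemma 5.** For every $A>0$ there is an outer flow with $\alpha\ge A$ on $[0,1]$.

*Proof.* Let $g(\rho)=15j_2(\rho)/\rho^2$, where $j_2$ is the spherical Bessel function, so that $g(0)=1$. Put
$$\mathsf Z=\tfrac12g(|x|)\,x_3\,(x_2,-x_1,0),\qquad \mathsf B=\mathsf Z+\operatorname{curl}\mathsf Z.$$
Each component of $\mathsf Z$ is $g(|x|)$ times a harmonic quadratic, so $-\Delta\mathsf Z=\mathsf Z$. Also $\operatorname{div}\mathsf Z=0$. Hence $\operatorname{curl}\mathsf B=\mathsf B$. Moreover $\nabla\mathsf B(0)=\operatorname{diag}(\frac12,\frac12,-1)$. The field $\mathsf B$ is entire of exponential type, and on $\mathbb R^3$ it is $O((1+|x|)^{-1})$ together with all its derivatives.

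For $\rho\ge1$, the fields $\mathsf B_\rho=\operatorname{curl}(e^{-|x|^2/\rho^2}\mathsf B)$ belong to $\mathcal H_1$, are uniformly bounded in $W^{4,\infty}$, and have the same gradient at $0$ as $\mathsf B$. We have
$$\mathbb P(\mathsf B_\rho\cdot\nabla\mathsf B_\rho)=\mathbb P\big((\operatorname{curl}\mathsf B_\rho-\mathsf B_\rho)\times\mathsf B_\rho\big).$$
The cross product and its derivatives are $O(\rho^{-1}(1+|x|)^{-2})$, so its $H^3$ norm is $O(1/\rho)$. By (F1), for large $\rho$ the solution $v$ with datum $\mathsf B_\rho$ is regular on $[0,2A]$ and stays within $O(1/\rho)$ of $\mathsf B_\rho$ in $C^1$.

The datum, and hence $v$, is equivariant under rotations about $e_3$ and under the rotation $\operatorname{diag}(1,-1,-1)$. This forces $v(t,0)=0$ and the required form of $\nabla v(t,0)$. For large $\rho$ the coefficient is at least $1/2$. Take $U(t)=2A\,v(2At)$ and apply (F3). ∎

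Given an outer flow and a large $T$, define for $0\le t\le T$
$$\gamma(t)=\exp\Big(-\int_0^{t/T}\alpha\Big),\qquad\beta(t)=\int_t^T\gamma,\qquad k=e^{\beta(0)/3}. \tag{2.1}$$
Thus $k=e^{c_UT}$, where $c_U>0$ depends only on $U$.

**Proposition 6.** There is an absolute constant $\kappa$ with the following property. Fix an outer flow $U$. Suppose that either $\nu=0$, or $U=0$ and $\nu=(kT)^{-2}$. For all large $T$, (1.1) has an axisymmetric regular solution on $[0,T]$ such that
$$\|u(0)\|_{H^3}\le T^\kappa,\qquad\|u(t)\|_{\dot H^\sigma}\ge T^{-\kappa}k^\sigma e^{-\beta(t)}-T^\kappa$$
for $0\le t\le T$ and $0<\sigma\le1$.

Sections 4–8 prove this proposition.

## 3. Proofs of the theorems

In Theorems 1 and 3(a), it suffices to find data in $H^\infty$. Indeed, divergence-free $C_c^\infty$ fields are dense among divergence-free $H^3$ fields, averaging over rotations preserves axisymmetry, and (F1) applies. We may also decrease $\sigma$, since $\|u\|_{\dot H^{\sigma'}}\le\|u\|_2+\|u\|_{\dot H^\sigma}$ for $0<\sigma'<\sigma$. So assume $\sigma<1/2$ in both proofs.

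**Proof of Theorem 1.** Choose $A$ with $3e^{-A\varepsilon^2}\le\sigma/2$, and take $U$ from Lemma 5. Since $\gamma(t+t')\le e^{-At/T}\gamma(t')$, we have $\beta(t)\le e^{-At/T}\beta(0)$. Therefore
$$k^\sigma e^{-\beta(t)}\ge k^{\sigma/2}\qquad\text{for }t\in[\varepsilon^2T,T].$$
Let $u$ be given by Proposition 6, and put
$$\tilde u(t,x)=\varepsilon T\mu^{-1}u(\varepsilon Tt,\mu x),\qquad\mu^{5/2-s}=T^{\kappa+2}.$$
This is a regular Euler solution on $[0,1/\varepsilon]$, and $\|\tilde u(0)\|_{H^s}\le\varepsilon/T$. For $t\in[\varepsilon,1/\varepsilon]$,
$$\|\tilde u(t)\|_{\dot H^\sigma}\ge\varepsilon T\mu^{\sigma-5/2}\big(T^{-\kappa}k^{\sigma/2}-T^\kappa\big).$$
The right side tends to infinity, because $k$ is exponential in $T$ and $\mu$ is a power of $T$. ∎

**Proof of Theorem 3(a).** Take $U=0$ and $\nu=(kT)^{-2}$, so that $\beta(t)=T-t$. Integrating over $[T-1,T]$ gives
$$\frac1T\int_0^T\|u\|_{\dot H^\sigma}\ge cT^{-\kappa-1}k^\sigma.$$
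The condition $\sigma>\sigma_*$ says exactly that we can choose $\lambda$ with
$$\frac2{1/2-s}<\lambda<\frac{2+\sigma}{1/2-\sigma}.$$
Put $\mu=k^\lambda$ and $\tilde u(t,x)=\mu\nu^{-1}u(\mu^2\nu^{-1}t,\mu x)$. This solves (1.1) with viscosity $1$ up to $t_*=T\nu\mu^{-2}$. As $T\to\infty$, we have $t_*\to0$ and
$$\|\tilde u(0)\|_{H^s}\le T^{\kappa+2}k^{2-\lambda(1/2-s)}\to0,\qquad\frac1{t_*}\int_0^{t_*}\|\tilde u\|_{\dot H^\sigma}\ge cT^{1-\kappa}k^{2+\sigma-\lambda(1/2-\sigma)}\to\infty.\qquad∎$$

**Proof of Theorem 3(b).** Let $\varrho=\|u_0\|_{H^s}>0$. Given $t$, define $N>0$ by $t\varrho N^{5/2-s}=c_0$, with $c_0$ a small absolute constant. Let $v$ be the regular solution with datum $\Pi_Nu_0$.

The quantity $Q=\|\nabla v\|_2+N^{-2}\|\nabla^3v\|_2$ satisfies
$$Q(0)\le2\varrho N^{1-s},\qquad Q'\le C\|\nabla v\|_\infty Q,\qquad\|\nabla v\|_\infty\le CN^{3/2}Q.$$
Hence $v$ is regular on $[0,t]$ and $\int_0^t\|\nabla v\|_\infty\le1$. On divergence-free fields, the evolution of $\partial_tf+\mathbb P(v\cdot\nabla f)=\Delta f$ is then bounded in $L^2$ and in $H^1$. Interpolation gives $\|v\|_{L^\infty H^s}\le C\varrho$.

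By (F2), $u-v$ has norm at most $C\varrho N^{-s}$ in $L^\infty L^2\cap L^2\dot H^1$. By interpolation and Hölder's inequality,
$$\frac1t\int_0^t\|u-v\|_{\dot H^{\sigma_*}}\le C\varrho N^{-s}t^{-\sigma_*/2}\le C\varrho^{1+\sigma_*/2}.\qquad∎$$

**Proof of Theorem 2.** Choose $s\le s_j\uparrow5/2$. Starting from $u^0=0$, we construct regular solutions $u^j$ on $[0,T_0]$ and numbers $N_j,\delta_j>0$.

At step $j$, Theorem 1 gives a regular solution $v^j$ on $[0,T_0]$ with
$$\|v^j(0)\|_{H^{s_j}}\le2^{-j}\min(\varepsilon,\delta_1,\dots,\delta_{j-1})$$
and $\|v^j(t)\|_{H^{1/j}}\ge j+2+\|u^{j-1}\|_{L^\infty H^1}$ on $[T_0/j,T_0]$. By (F4), we can choose $x_j$ so that the solution $u^j$ with datum $u^{j-1}(0)+v^j(0,\cdot-x_j)$ is regular and satisfies
$$\sup_t\|u^j-u^{j-1}\|_{C^j(\{|x|\le j\})}\le2^{-j},\qquad\|u^j(t)\|_{H^{1/j}}\ge j+1\ \text{ on }[T_0/j,T_0].$$
The trajectory of $u^j$ is compact in $H^1$. So there is $N_j$ with $\|\Pi_{N_j}u^j(t)\|_{H^{1/j}}\ge j$ on $[T_0/j,T_0]$. Set
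$$\delta_j=2^{-j}(1+N_j)^{-1}\exp\Big(-\int_0^{T_0}\|\nabla u^j\|_\infty\Big).$$

The data $u^j(0)$ converge in every $H^{s'}$, $s'<5/2$, to some $u_0$ with $\|u_0\|_{H^s}\le\varepsilon$. For $i>j$ we have $\|u^i(0)-u^j(0)\|_2\le\delta_j$, so (F2) gives
$$\|u^i-u^j\|_{L^\infty L^2}\le2^{-j}(1+N_j)^{-1}. \tag{3.1}$$
Thus $u^j$ converges in $C([0,T_0];L^2\cap C^\infty_{\rm loc})$ to an energy-conserving solution $u$.

By (F2), (3.1) also holds with $u^i$ replaced by any admissible solution with datum $u_0$. This proves uniqueness. It also gives $\|\Pi_{N_j}u(t)\|_{H^{1/j}}\ge j-1$ for $t\ge T_0/j$. Letting $j\to\infty$ shows that $u(t)\notin H^\sigma$ for all $t,\sigma>0$. ∎

**Proof of Theorem 4.** Choose $1\ge\sigma_j\downarrow\sigma_*$ with $\sigma_j>\sigma_*$. Let $\mathcal O_j$ be the set of $u_0$ for which there are $t<1/j$, $N>0$ and a regular solution $v$ on $[0,t]$ such that
$$\frac1t\int_0^t\|\Pi_Nv\|_{H^{\sigma_j}}>j+(1+N)\,e^{\int_0^t\|\nabla v\|_\infty}\|u_0-v(0)\|_2.$$
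This set is open in $H^s$.

To see that it is dense, take any $H^\infty$ datum and its local regular solution. Use (F4) to add a distant copy of a solution from Theorem 1 (with $t=2\varepsilon$) or Theorem 3(a), where $\sigma=\sigma_j$ and $\varepsilon$ is small. The resulting regular solution $v$ has $\frac1t\int_0^t\|v\|_{H^{\sigma_j}}>j$. Taking $N$ large shows that $v(0)\in\mathcal O_j$, and $v(0)$ is within $\varepsilon$ of the given datum.

If $u_0\in\mathcal O_j$, then by (F2) every admissible solution defined up to time $1/j$ has $\frac1t\int_0^t\|u\|_{H^{\sigma_j}}>j$ for some $t<1/j$. Apply Baire's theorem to $\bigcap_j\mathcal O_j$. ∎

## 4. The column and the coordinates

Fix $U$ and let $T$ be large. Constants $C,c>0$ may depend on $U$ but not on $T$. In particular $c\le\gamma\le C$. Set
$$\eta=T^{-N_0},\qquad L=\eta^{-4},\qquad R=L^2.$$
These are the final size of the wave, the length of the column, and the scale of the outer flow. The absolute constant $N_0\ge1$ is chosen in Section 7. The letter $q$ denotes absolute exponents that do not depend on $N_0$. Recall that $k$ exceeds every fixed power of $T$.

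Write $y_h=(y_1,y_2,0)$, $r=|y_h|$, $Jy=(-y_2,y_1,0)$, and let $(e_r,e_\varphi,e_3)$ be the cylindrical frame. All velocity fields below are real and axisymmetric. For such a field, $(Jy\cdot\nabla)V=JV$.

### 4.1. Coordinates of the outer flow

Let $X$ be the flow map of $U$. Then $X-\mathrm{id}$ and $\partial_tX$ are bounded in some $\mathcal H_c$. Indeed, Gronwall's inequality gives $|\operatorname{Im}X(t,z)|\le C|\operatorname{Im}z|$, so $X$ extends holomorphically to a thin tube, where $|X-z|\le C$. The mean value inequality bounds $|U(t,X(t,z))|^2$ by a constant times the integral of $|U(t)|^2$ over the part of a larger tube within distance $C$ of $z$. This bound is integrable in $\operatorname{Re}z$.

The Euler solution $u^{\rm o}(t,x)=\frac RTU(\frac tT,\frac xR)$ has flow map $\Phi(t,z)=RX(\frac tT,\frac zR)$. Define
$$F=\nabla\Phi,\qquad G=F^{\mathsf T}F,\qquad K=2F^{\mathsf T}\partial_tF,\qquad\Gamma(w,w)=F^{\mathsf T}\nabla^2\Phi(w,w).$$
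Then $\det F=1$ and $cI\le G\le CI$. The values of $G$ and $K$ at $z=0$ are
$$G_0=\operatorname{diag}(\gamma^{-1},\gamma^{-1},\gamma^2),\qquad K_0=\partial_tG_0.$$

Write $u(t,\Phi)=\partial_t\Phi+Fw$. The material derivative becomes $\partial_t+w\cdot\nabla_z$, and $F^{\mathsf T}\partial_t^2\Phi$ is a gradient. After multiplication by $F^{\mathsf T}$, equation (1.1) therefore becomes
$$G(\partial_tw+w\cdot\nabla w)+Kw+\Gamma(w,w)+\nabla p=\nu\Delta w,\qquad\operatorname{div}w=0. \tag{4.1}$$
The viscous term has this form because $\Phi=\mathrm{id}$ whenever $\nu>0$.

### 4.2. The column

Put
$$\Omega=\tfrac12e^{1-r^4},\qquad S=-r\,\partial_r\Omega=2r^4e^{1-r^4},\qquad\chi=e^{-y_3^2/L^2},\qquad\bar w=\gamma\chi\Omega\,Jy.$$
Let $\bar a=\partial_t\bar w+\bar w\cdot\nabla\bar w=\partial_t\bar w-\gamma^2\chi^2\Omega^2y_h$. Since $G_0\bar w$ does not depend on time,
$$G_0\bar a+K_0\bar w=\nabla_h\bar p,\qquad\bar p=\gamma\chi^2\int_r^\infty\Omega(\rho)^2\rho\,d\rho, \tag{4.2}$$
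where $\nabla_h=(\partial_1,\partial_2,0)$.

Define a matrix $M$ by $MV=2\Omega JV+(V\cdot\nabla\Omega)Jy$. Then
$$\bar w\cdot\nabla V+V_h\cdot\nabla\bar w=\gamma\chi MV,\qquad\gamma G_0M=M,\qquad MV\cdot V=-SV_rV_\varphi. \tag{4.3}$$
In the frame $(e_r,e_\varphi)$, the horizontal block of $M$ is $\begin{pmatrix}0&-2\Omega\\2\Omega-S&0\end{pmatrix}$. The profile was chosen so that
$$0\le S\le2\ \text{ everywhere},\qquad M^{\mathsf T}(e_r+e_\varphi)=-(e_r+e_\varphi)\ \text{ at }r=1. \tag{4.4}$$

### 4.3. Following the mean flow

Our unknown is a field $V(t,y,\theta)$ on $[0,T]\times\mathbb R^3\times\mathbb T$, which will be evaluated at $\theta=ky_3$. Its Fourier coefficients in $\theta$ are denoted $V^{(n)}$. Put
$$D=\nabla_y+ke_3\partial_\theta,\qquad D^2=D\cdot D.$$
Let $\mathbb P_k$ be the $L^2$-orthogonal projection onto fields with $D\cdot V=0$. It is a Fourier multiplier.

Given $V=\mathbb P_kV$, define
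$$\psi=\int_0^tV_3^{(0)},\qquad h=1+\partial_3\psi,\qquad E=I+e_3(\nabla\psi)^{\mathsf T},\qquad B=h^{-1}E,\qquad\tilde V=V-V_3^{(0)}e_3.$$
If $\|\nabla\psi\|_\infty\le1/2$, then $z=y+\psi(t,y)e_3$ is a change of variables with Jacobian matrix $E$ and determinant $h$. At the point $z$, set
$$w=\bar w(t,y)+B(t,y)\,V(t,y,ky_3). \tag{4.5}$$
This field is divergence free in $z$. The first term is an axisymmetric pure swirl. By the Piola identity, the divergence of the second is $h^{-1}D\cdot V=0$.

We have $E\bar w=\bar w$ and $Ee_3=he_3$. Consequently $\nabla_z$ and $\partial_t+w\cdot\nabla_z$ become
$$D^\psi=E^{-\mathsf T}D,\qquad\mathcal T=\partial_t+\bar w\cdot\nabla+h^{-1}\tilde V\cdot D.$$
For $a=F,G,K,\Gamma$, write $a^\psi(t,y)=a(t,y+\psi e_3)$. With $w=\bar w+BV$ regarded as a function of $(t,y,\theta)$, put
$$\mathcal E(V)=E^{\mathsf T}\Big[G^\psi\mathcal Tw+K^\psi w+\Gamma^\psi(w,w)-\nu(D^\psi\cdot D^\psi)w\Big]. \tag{4.6}$$
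If $\mathbb P_k\mathcal E(V)=0$, then $D\times\mathcal E(V)=0$. Its restriction to $\theta=ky_3$ is then a gradient in $y$, so the bracket is a gradient in $z$. Hence (4.5) solves (4.1).

The purpose of $\psi$ is that $\tilde V_3$ has no zero mode. The constraint $D\cdot V=0$ therefore gives
$$k\,\widehat{\tilde V_3}(\xi,n)=-\frac{\xi\cdot\hat V(\xi,n)}{n}\quad(n\ne0),\qquad\widehat{\tilde V_3}(\xi,0)=0. \tag{4.7}$$
This removes the factor $k$ from $\tilde V\cdot D=\tilde V\cdot\nabla+k\tilde V_3\partial_\theta$.

## 5. Analytic norms

From now on, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\mathbb R^3\times\mathbb T)$. We identify symbols with their Fourier multipliers. For $\zeta=(\xi,n)\in\mathbb R^3\times\mathbb Z$, put
$$[\xi]=T^{-2}|\xi_h|+T^2|\xi_3|,\qquad\langle\zeta\rangle=1+[\xi]+|n|,\qquad d=\langle\zeta\rangle^{1/2}+\nu^{1/2}|\xi+kne_3|,$$
$$\phi=(2-t/T)\langle\zeta\rangle+\beta(t)|n|,\qquad m=\langle\zeta\rangle^5e^\phi.$$
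The functions $\langle\zeta\rangle$, $d$ and $\phi$ are even and subadditive in $\zeta$. Also
$$|\xi|\le T^2[\xi],\qquad\langle\zeta\rangle^{1/2}\le d\le2\langle\zeta\rangle.$$
For $j=-1,0,1$, define the time-dependent norms $\|f\|_j=\|md^jf\|$. Define Banach spaces of functions on $[0,T]$ by
$$\|f\|_{\mathcal X}=\operatorname*{ess\,sup}_t\|f\|_0,\qquad\|f\|_{\mathcal Z}^2=\int_0^T\|f\|_{-1}^2,$$
$$\|f\|_{\mathcal Y}^2=\|f\|_{\mathcal X}^2+\frac1T\int_0^T\big(\|f\|_1^2+\|\partial_tf\|_{-1}^2\big).$$

**Lemma 7.** The following maps have norm at most $CT^q$.

(a) The inclusions $\mathcal X\subset\mathcal Z$ and $\mathcal X\subset L^\infty W^{1,\infty}$, and the products $\mathcal X\times\mathcal X\to\mathcal X$, $\mathcal X\times\mathcal Z\to\mathcal Z$ and $\mathcal Y\times\mathcal Y\to\mathcal Y$.

(b) The map $(f,g)\mapsto(\Lambda f)(\Lambda'g)$ from $\mathcal Y\times\mathcal Y$ to $\mathcal Z$, for any multipliers with $|\Lambda|,|\Lambda'|\le\langle\zeta\rangle$.

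(c) The map $g\mapsto\langle\zeta\rangle\int_0^tg$ from $\mathcal Y$ to $\mathcal Y$.

*Proof.* Suppose $\zeta=\zeta'+\zeta''$ and $\langle\zeta''\rangle\le\langle\zeta'\rangle$. Subadditivity gives $d(\zeta)^{\pm1}\le2d(\zeta')^{\pm1}d(\zeta'')$, and hence
$$(md^j)(\zeta)\le C\,(md^j)(\zeta')\,\langle\zeta''\rangle e^{\phi(\zeta'')}.$$
Since $\sum_n\int\langle\zeta\rangle^{-6}d\xi\le CT^2$, we also have
$$\|\langle\zeta\rangle e^\phi\hat g\|_{L^1}\le CT\|\langle\zeta\rangle^{-1}g\|_0.$$
This gives the second inclusion, and the first is immediate. Young's inequality now yields
$$\|fg\|_j\le CT\big(\|f\|_j\|\langle\zeta\rangle^{-1}g\|_0+\|\langle\zeta\rangle^{-1}f\|_0\|g\|_j\big). \tag{5.1}$$
The product bounds in (a) follow because $\|\langle\zeta\rangle^{-1}g\|_0\le2\|g\|_{-1}\le2\|g\|_0$. Part (b) follows from (5.1) with $j=-1$, because $\|\Lambda f\|_{-1}\le\|f\|_1$.

For (c), put $f=\langle\zeta\rangle\int_0^tg$. Then
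$$m(t)|\hat f(t)|\le\int_0^t\langle\zeta\rangle e^{-(t-t')\langle\zeta\rangle/T}\,m(t')|\hat g(t')|\,dt'.$$
As a function of time, the kernel has $L^1$ norm at most $T$ and $L^2$ norm at most $T^{1/2}d$. Thus $\int\|f\|_1^2\le T^2\int\|g\|_1^2$ and $\|f\|_{\mathcal X}^2\le T\int\|g\|_1^2$. Finally, $\|\partial_tf\|_{-1}\le\|g\|_1$. ∎

### Coefficients

For a coefficient $a(y)=\int e^{iy\cdot\xi}\,\hat a(d\xi)$, put
$$|a|_*=\int e^{9[\xi]}\,|\hat a|(d\xi),\qquad|a|_{**}=\int(e^{9[\xi]}-1)\,|\hat a|(d\xi).$$
Let $\omega$ be any of $md^j$, $d^j$ or $\langle\zeta\rangle^{-1/2}$. Then $|\log\omega(\xi,n)-\log\omega(\xi',n)|\le9[\xi-\xi']$. By Young's inequality, as operators on $L^2$,
$$\|\omega a\omega^{-1}\|\le|a|_*,\qquad\|\omega a\omega^{-1}-a\|\le|a|_{**}. \tag{5.2}$$

Each of $G$, $TK$, $T\partial_tG$ and $R\Gamma$ has the form $\mathsf a(y/R)$, where $\mathsf a$ is a constant plus a function bounded in $\mathcal H_c$. Scaling gives
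$$|G|_*+T|K|_*+T|\partial_tG|_*+R|\Gamma|_*\le C,\qquad|G|_{**}\le CT^2/R, \tag{5.3}$$
$$|\partial_3^ja|_*\le C\,j!\,(C/R)^j\qquad(a=G,\,K,\,R\Gamma;\ j\ge1). \tag{5.4}$$

The column coefficients have the form $a(y)=\mathsf a(Y)$, where $Y=(y_1,y_2,y_3/L)$ and $\mathsf a$ is entire and rapidly decreasing on tubes. Since $L\ge T^4$, scaling gives
$$|a|_*+T^2|a|_{**}+L^{-1/2}\|a\|_0\le C\|\mathsf a\|_{\mathcal H_c}.$$
In particular,
$$|a|_*\le C,\quad|a|_{**}\le CT^{-2},\quad\|a\|_0\le C\eta^{-2}\qquad(a=\chi M,\ \chi\Omega,\ \bar w,\ \nabla\bar w,\ \bar a). \tag{5.5}$$
A derivative $\partial_3$ gains a factor $1/L$. So does multiplication by $G-G_0$ or $K-K_0$, since both are $O(|Y|/L)$ on a fixed tube in $Y$. Therefore
$$|a|_*\le C\eta^4,\qquad\|a\|_0\le C\eta^2 \tag{5.6}$$
for $a=\partial_3\bar w$, $\partial_3\bar p$, $(G-G_0)\chi M$, $(G-G_0)\chi S$, $(G-G_0)\bar a$ and $(K-K_0)\bar w$.

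## 6. The linear estimate

Put
$$\mathcal LV=G\partial_tV+KV+\chi MV-\nu D^2V.$$

**Lemma 8.** Let $f\in\mathcal Z$ and $V^{\rm in}=\mathbb P_kV^{\rm in}$ be axisymmetric, with $\|V^{\rm in}\|_0<\infty$ at $t=0$. There is a unique axisymmetric $V=\mathbb P_kV\in\mathcal Y$ such that $\mathbb P_k\mathcal LV=\mathbb P_kf$ and $V(0)=V^{\rm in}$. It satisfies
$$\|V\|_{\mathcal Y}\le C\big(\|V^{\rm in}\|_0+T^{1/2}\|f\|_{\mathcal Z}\big).$$

*Proof.* Uniqueness follows from the unweighted $L^2$ energy estimate. For existence, replace $\mathbb P_k$ by $\mathbb P_k\mathbf 1_{\langle\zeta\rangle\le N}$ and truncate the datum. Since $G\ge cI$, this gives a linear ODE in the range of that projection, and the ODE preserves axisymmetry. It suffices to prove the estimate for these solutions, uniformly in $N$, and to take a weak limit.

Pair the equation with $m^2d^{-2}\partial_tV$. By (5.2), (5.3) and (5.5),
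$$\|\partial_tV\|_{-1}\le C(\|V\|_1+\|f\|_{-1}). \tag{6.1}$$

Next pair it with $m^2V$, and put $W=mV$. We have
$$m\partial_tV=\partial_tW+T^{-1}\langle\zeta\rangle W+\gamma|n|W.$$
Applying (5.2) with $\omega=m/d$ and with $\omega=1/d$ gives
$$\|d^{-1}(mGm^{-1}-G)d\|\le CT^2/R.$$
Applying it with $\omega=\langle\zeta\rangle^{-1/2}$ gives $(G\langle\zeta\rangle W,W)\ge c\|\langle\zeta\rangle^{1/2}W\|^2$. The viscous term contributes $\nu\|DW\|^2$. The contributions of $K$, of $\partial_tG$, and of the commutator of $m$ with $\chi M$ are at most $CT^{-1}\|W\|^2$. We obtain
$$\begin{aligned}&\frac12\frac d{dt}(GW,W)+\frac cT\|V\|_1^2+\gamma(G|n|W,W)+(\chi MW,W)\\&\qquad\le\frac CT\|W\|^2+\Big(\|f\|_{-1}+\frac{CT^2}R\|\partial_tV\|_{-1}\Big)\|V\|_1.\end{aligned} \tag{6.2}$$
The coefficients do not depend on $\theta$. We may therefore treat $W^{(0)}$ and $W'=W-W^{(0)}$ separately in the last two terms on the left.

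*Nonzero modes.* By (4.3), (4.4) and (5.6), pointwise,
$$-\chi MW'\cdot W'\le\tfrac12\chi S|W_h'|^2\le\tfrac12\chi S\,\gamma\,G_0W'\cdot W'\le\gamma\,GW'\cdot W'+C\eta^4|W'|^2.$$
Since $|n|\ge1$ on these modes, the term $\gamma(G|n|W,W)$ absorbs the integral of the first term on the right.

*Zero mode.* The field $W^{(0)}$ is axisymmetric and divergence free, so
$$rW_r^{(0)}=-\int_0^r\partial_3W_3^{(0)}\,\rho\,d\rho.$$
Take the Fourier transform in $y_3$ only. Hardy's inequality in the variable $r^2$ gives
$$\|\hat W^{(0)}_r/r\|_{L^2(\mathbb R^2)}\le|\xi_3|\,\|\hat W_3^{(0)}\|_{L^2(\mathbb R^2)}.$$
Both $S$ and $rS$ are bounded, and $\min(1,|\xi_3|)\le|\xi_3|^{1/2}\le d/T$. Hence
$$\|SW_r^{(0)}\|\le C\|\min(1,|\xi_3|)W^{(0)}\|\le CT^{-1}\|V\|_1.$$
By (4.3), $|(\chi MW^{(0)},W^{(0)})|\le CT^{-1}\|V\|_1\|W\|$.

Insert these bounds and (6.1) into (6.2). Since $R\ge T^8$, Young's inequality gives
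$$\frac d{dt}(GW,W)+\frac cT\|V\|_1^2\le\frac CT(GW,W)+CT\|f\|_{-1}^2.$$
Gronwall's inequality on $[0,T]$ and (6.1) finish the proof. ∎

## 7. The nonlinear problem

Let $\mathcal B$ be the set of real axisymmetric $V=\mathbb P_kV$ with $\|V\|_{\mathcal Y}\le T\eta$. Let $\mathcal W$ be one of $\mathcal X,\mathcal Y,\mathcal Z$. We write $O_{\mathcal W}(\eta^j)$ for a map $\mathcal B\to\mathcal W$ that is bounded by $CT^q\eta^j$ and has Lipschitz constant at most $CT^q\eta^{j-1}$. Under the products in Lemma 7, the orders $j$ add.

**Lemma 9.** If $N_0$ is a sufficiently large absolute constant, then on $\mathcal B$
$$\mathcal E(V)=\nabla\bar p+\mathcal LV-\mathcal N(V),\qquad\mathcal N(V)=O_{\mathcal Z}(\eta^2).$$

*Proof.* By Lemma 7(c), $\psi$ and $\nabla\psi$ are $O_{\mathcal Y}(\eta)$. For $N_0$ large, Neumann series in the algebra $\mathcal Y$ show that $h^{-1}-1$, $E^{\pm1}-I$ and $B-I$ are $O_{\mathcal Y}(\eta)$. Thus
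$$BV=V+O_{\mathcal Y}(\eta^2).$$

*Transport.* By (4.7) and Lemma 7(b),
$$\tilde V\cdot D(BV)=\tilde V\cdot\nabla(BV)+(k\tilde V_3)\,\partial_\theta(BV)=O_{\mathcal Z}(\eta^2).$$
Axisymmetry gives $\bar w\cdot\nabla(BV)=\gamma\chi\Omega\,JBV$. By (5.5) and (5.6),
$$h^{-1}\tilde V\cdot\nabla\bar w=V_h\cdot\nabla\bar w+O_{\mathcal Z}(\eta^2).$$
Using (4.3), we conclude that
$$\mathcal Tw=\bar a+\partial_tV+\gamma\chi MV+O_{\mathcal Z}(\eta^2). \tag{7.1}$$

*Composed coefficients.* For $a=G,K,R\Gamma$, (5.4) gives
$$a^\psi-a=\sum_{j\ge1}\frac{\psi^j\,\partial_3^ja}{j!}=O_{\mathcal X}(\eta^9).$$
By (5.5), $w=O_{\mathcal X}(\eta^{-2})$ and $\mathcal Tw=O_{\mathcal Z}(\eta^{-2})$. Replacing $G^\psi,K^\psi$ by $G,K$ in (4.6) therefore costs $O_{\mathcal Z}(\eta^7)$. Since $R^{-1}=\eta^8$, we also have $\Gamma^\psi(w,w)=O_{\mathcal Z}(\eta^4)$.

*Viscosity.* The difference $\nu(D^\psi\cdot D^\psi-D^2)f$ is a sum of terms $a\,\nu^{1/2}D_i(a'\nu^{1/2}D_lf)$. Each of $a,a'$ is either $1$ or $O_{\mathcal X}(\eta)$, and at least one is of the second kind. We have $\|\nu^{1/2}Df\|_{j-1}\le\|f\|_j$ for $j=0,1$. Also $\|\nu^{1/2}\nabla\bar w\|_0\le\eta^2$, because $\nu\le k^{-2}$. Applying (5.1) to these terms, with $f=BV$ and with $f=\bar w$, gives
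$$\nu(D^\psi\cdot D^\psi)w=\nu D^2V+O_{\mathcal Z}(\eta^2).$$

*Conclusion.* By (4.2), (4.3) and (5.6),
$$G\bar a+K\bar w=\nabla_h\bar p+O_{\mathcal Z}(\eta^2),\qquad\gamma G\chi MV=\chi MV+O_{\mathcal Z}(\eta^2).$$
Together with (7.1), this shows that the bracket in (4.6) equals $\nabla_h\bar p+\mathcal LV+O_{\mathcal Z}(\eta^2)$.

The matrix $E^{\mathsf T}=I+\nabla\psi\,e_3^{\mathsf T}$ fixes horizontal vectors, so it fixes $\nabla_h\bar p$. Since $\mathcal LV=O_{\mathcal Z}(\eta)$, we have $(E^{\mathsf T}-I)\mathcal LV=O_{\mathcal Z}(\eta^2)$. Finally, $\partial_3\bar p=O_{\mathcal Z}(\eta^2)$ by (5.6). ∎

### The initial wave

Define
$$b(y)=c_T\exp\big(-T^4(r^2-1)^2-T^{-4}y_3^2\big)\,(y_h+Jy),$$
where $c_T>0$ is chosen so that $\|b\cos\theta\|=1$. For each of the eight vectors $\upsilon=3(\pm T^{-2},\pm T^{-2},\pm T^2)$, the holomorphic extension of $b$ satisfies
$$|b(y+i\upsilon)|\le Cc_T(1+r)\exp\big(-\tfrac14T^4(r^2-1)^2-T^{-4}y_3^2\big).$$
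Since $e^{3[\xi]}\le\sum_\upsilon e^{\upsilon\cdot\xi}$, Plancherel's theorem gives the first bound below. The other two follow by direct integration:
$$\|e^{3[\xi]}b\|\le C,\qquad\|(r-1)b\|\le CT^{-2},\qquad\big\||y|\,b\big\|\le CT^2. \tag{7.2}$$
Put
$$\Xi=\mathbb P_k(b\cos\theta),\qquad V^{\rm in}=\eta e^{-\beta(0)}\,\Xi.$$
Then $\|V^{\rm in}\|_0\le C\eta$ at $t=0$. The field $b$ is horizontal, and $|\xi_h|/|\xi\pm ke_3|\le2|\xi|/k$. Hence
$$\|\Xi-b\cos\theta\|\le CT^2/k. \tag{7.3}$$

### The fixed point

Send $V\in\mathcal B$ to the solution given by Lemma 8 with datum $V^{\rm in}$ and force $\mathcal N(V)$. This map has values of norm at most $C\eta+CT^q\eta^2$, and Lipschitz constant at most $CT^q\eta$.

Only finitely many exponents $q$ have occurred. Fix $N_0$ larger than each of them by at least $1$. For large $T$ the map is then a contraction of $\mathcal B$. Its fixed point satisfies $\mathbb P_k\mathcal E(V)=0$ and
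$$\|V\|_{\mathcal Y}\le C\eta,\qquad T^{1/2}\|\mathcal N(V)\|_{\mathcal Z}\le C\eta/T,\qquad\|\nabla\psi\|_{L^\infty W^{1,\infty}}\le C/T. \tag{7.4}$$

Since $m\ge e^{\langle\zeta\rangle}$, the field $v(t,y)=V(t,y,ky_3)$ lies in $H^1(0,T;H^j)$ for every $j$. By Section 4, we have constructed an axisymmetric regular solution $u$ of (1.1) on $[0,T]$.

Its datum is $u^{\rm o}(0)+\bar w(0)+v(0)$. By (7.2) and (2.1), $\|v(0)\|_{H^3}\le C\eta k^3e^{-\beta(0)}=C\eta$. Hence
$$\|u(0)\|_{H^3}+\|u^{\rm o}\|_{L^\infty H^3}+\|\bar w\|_{L^\infty H^3}\le CR^{5/2}. \tag{7.5}$$

## 8. Growth of the wave

Let $\mathcal I(t)=(GV,\Xi)$. Since $\Xi=\mathbb P_k\Xi$, the equation gives
$$\mathcal I'-\gamma\mathcal I=(V,\mathcal R)+(\mathcal N(V),\Xi),$$
where
$$\mathcal R=(\partial_tG-K)^{\mathsf T}\Xi-\chi M^{\mathsf T}\Xi-\gamma G\Xi+\nu D^2\Xi.$$
The field $b$ is parallel to $e_r+e_\varphi$. By (4.4) and the identities $\gamma G_0b=b$ and $K_0=\partial_tG_0$,
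$$|\chi M^{\mathsf T}b+b|+|\gamma Gb-b|+|(\partial_tG-K)^{\mathsf T}b|\le C\big(|r-1|+|y|/L\big)|b|.$$
Also $\|\nu D^2\Xi\|\le C\nu k^2\le CT^{-2}$. With (7.2) and (7.3), this gives $\|\mathcal R\|\le CT^{-2}$.

Both $\mathcal R$ and $\Xi$ contain only the modes $n=\pm1$, on which $m\ge m/d\ge e^{\beta(t)}$. Since $\beta'=-\gamma$, it follows that
$$|(e^\beta\mathcal I)'|\le CT^{-2}\|V\|_0+\|\mathcal N(V)\|_{-1}.$$
By (7.4), the right side has integral at most $C\eta/T$ over $[0,T]$. At $t=0$ we have $G=I$, so $e^{\beta(0)}\mathcal I(0)=\eta\|\Xi\|^2=\eta(1+o(1))$. Therefore $\mathcal I(t)\ge\frac12\eta e^{-\beta(t)}$. Since $V$ is real, this implies
$$\|V^{(1)}(t)\|_{L^2(\mathbb R^3)}\ge c\,\eta e^{-\beta(t)}\qquad(0\le t\le T). \tag{8.1}$$

We now return to physical variables. We have $\hat v(\xi)=\sum_n\widehat{V^{(n)}}(\xi-nke_3)$. Since $m\ge e^{T^{-2}|\xi|+|n|}$, (7.4) gives
$$\sum_n\big\|\widehat{V^{(n)}}\big\|_{L^2(|\xi|\ge k/2)}\le C\eta\,e^{-k/(2T^2)}.$$
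This is negligible compared with (8.1), because $e^{-\beta}\ge k^{-3}$. Restricting $\hat v$ to the ball $|\xi-ke_3|\le k/2$ yields
$$\|v(t)\|_{H^\sigma}\ge c\,\eta\,k^\sigma e^{-\beta(t)}\qquad(0<\sigma\le1). \tag{8.2}$$

Put $\Psi(t,y)=\Phi(t,y+\psi e_3)$. By construction,
$$v=B^{-1}\Big[(F^\psi)^{-1}\,(u-u^{\rm o})\circ\Psi-\bar w\Big].$$
By (7.4), $\Psi$ is bi-Lipschitz and the matrices $B^{-1}$ and $(F^\psi)^{-1}$ are bounded in $W^{1,\infty}$, all uniformly in $T$. Composition with $\Psi$ and multiplication by these matrices are thus bounded on $L^2$ and $H^1$, and hence on $H^\sigma$. With (7.5) and the energy inequality, this gives
$$\|v(t)\|_{H^\sigma}\le C\|u(t)\|_{\dot H^\sigma}+CR^{5/2}.$$
Since $\eta=T^{-N_0}$ and $R^{5/2}=T^{20N_0}$, this bound, (8.2) and (7.5) prove Proposition 6 with $\kappa=20N_0+1$. ∎

## References

[ABC] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.

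[ACM] G. Alberti, G. Crippa, A. Mazzucato, *Loss of regularity for the continuity equation with non-Lipschitz velocity field*, Ann. PDE 5 (2019).

[B] B. J. Bayly, *Three-dimensional centrifugal-type instabilities in inviscid two-dimensional flows*, Phys. Fluids 31 (1988).

[BB] C. Bardos, S. Benachour, *Domaine d'analycité des solutions de l'équation d'Euler dans un ouvert de $\mathbb R^n$*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

[BH] Z. Bradshaw, J. Hudson, *Time asymptotics, time regularity and separation rates for Navier–Stokes flows in supercritical solution classes*, arXiv:2508.00714.

[BL] J. Bourgain, D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).

[C] C. P. Calderón, *Existence of weak solutions for the Navier–Stokes equations with initial data in $L^p$*, Trans. Amer. Math. Soc. 318 (1990).

[Ch] C. Cheverry, *Cascade of phases in turbulent flows*, arXiv:math/0402408.

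[CMO] D. Córdoba, L. Martínez-Zoroa, W. Ożański, *Instantaneous gap loss of Sobolev regularity for the 2D incompressible Euler equations*, arXiv:2210.17458.

[CX] Q. Chen, Y. Xie, *Vortex ring expansion mechanism for strong ill-posedness of the Navier–Stokes equations*, arXiv:2612.03927.

[EP] T. Elgindi, F. Pasqualotto, arXiv:2310.19780.

[JMO] I.-J. Jeong, L. Martínez-Zoroa, W. Ożański, *Instantaneous continuous loss of Sobolev regularity for the 3D incompressible Euler equation*, arXiv:2508.06333.

[KP] T. Kato, G. Ponce, *Commutator estimates and the Euler and Navier–Stokes equations*, Comm. Pure Appl. Math. 41 (1988).

[KV] I. Kukavica, V. Vicol, *On the radius of analyticity of solutions to the three-dimensional Euler equations*, Proc. Amer. Math. Soc. 137 (2009).

[L1] X. Luo, *Illposedness of incompressible fluids in supercritical Sobolev spaces*, arXiv:2404.07813.

[L2] X. Luo, *Sharp norm inflation for 3D Navier–Stokes equations in supercritical spaces*, arXiv:2504.08288.

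[LH] A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).

[LO] C. D. Levermore, M. Oliver, *Analyticity of solutions for a generalized Euler equation*, J. Differential Equations 133 (1997).

[MB] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[O] OpenAI, *Finite time blowup for the Euler equation*, preprint, 2026. See also the exposition by F. Zheng, arXiv:2610.02509.

[SSBF] C. Sulem, P.-L. Sulem, C. Bardos, U. Frisch, *Finite time analyticity for the two and three dimensional Kelvin–Helmholtz instability*, Comm. Math. Phys. 80 (1981).

[SWZ] F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.

[W] E. Wiedemann, *Weak-strong uniqueness in fluid dynamics*, in *Partial Differential Equations in Fluid Mechanics*, Cambridge University Press, 2018.
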